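\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\pr}{\partial}
\newcommand{\ddbar}{\overline\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Sobolev Density of Contact Forms Adapted to Open Books]{On the Sobolev Density of Contact Forms Adapted to Open Books}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

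\begin{abstract}
Let $X$ be a closed manifold of dimension $2n+1$ and let $\alpha$ be a contact form on $X$. By a theorem of Giroux and Mohsen, some positive multiple $e^u\alpha$ is adapted to an open book. Presas conjectured that $u$ can be taken uniformly small. We prove, in every dimension, that $u$ can be taken small in $W^{2,p}$ for any $p<\infty$. Thus every Reeb vector field is a $W^{1,p}$-limit of smooth Reeb vector fields which have a global hypersurface of section.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}\label{s:intro}

Let $X$ be a closed manifold of dimension $2n+1$, $n\geq1$, and let $\alpha$ be a contact form on $X$ with kernel $\xi$ and Reeb vector field $R=R_\alpha$. An open book on $X$ consists of a closed submanifold $B$ of codimension two, the binding, and a fibration $\theta\colon X\setminus B\to S^1$ which is the angular coordinate on a neighborhood $B\times D^2$ of $B$. The fibers of $\theta$ are the pages. Following Giroux~\cite{Gi02}, $\alpha$ is \emph{adapted} to the open book if $d\alpha$ is symplectic on the pages and $\alpha$ restricts to a contact form on $B$ which orients $B$ as their boundary. Then $R$ is tangent to the binding and transverse to the pages. If moreover $d\theta(R)$ is bounded away from zero, each page is a global hypersurface of section: every orbit outside $B$ meets it within bounded time, and the flow reduces to a symplectic return map. The basic existence result is the following~\cite[Th\'eor\`eme 10]{Gi02}.

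\begin{theorem}[Giroux--Mohsen]\label{t:GM}
There is $u\in\cC^\infty(X,\R)$ such that $e^u\alpha$ is adapted to an open book.
\end{theorem}

Theorem~\ref{t:GM} gives no bound on $u$, so it does not relate the open book to the flow of the given form. In dimension three the corresponding dynamical question is well understood. Global surfaces of section were constructed by Hofer, Wysocki and Zehnder~\cite{HWZ98} on strictly convex energy levels. Birkhoff sections were obtained for generic Reeb flows in~\cite{CM22,CDHR}, and recently for all Reeb flows by Cristofaro-Gardiner and Edtmair~\cite{CE26}. These works use holomorphic curves in four-manifolds. In higher dimension a binding must be an invariant submanifold of dimension $2n-1\geq3$, which a given flow has no evident reason to possess. Sections are known for special systems, such as the spatial restricted three-body problem~\cite{MvK22}.

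This leads to the problem of how closely an arbitrary contact form can be approximated by adapted ones. Presas~\cite[Remark 3.8]{Pr14} conjectured that approximation in $\cC^0$ is possible. He also observed that this calls for better control of derivatives along $R$ than is available in the asymptotically holomorphic theory of Ibort, Mart\'inez-Torres and Presas~\cite{IMP00}, on which Theorem~\ref{t:GM} rests. The purpose of this paper is to solve the problem with control of two derivatives. Volumes and Sobolev norms refer to a fixed Riemannian metric on $X$; further notation is collected in Section~\ref{s:prelim}.

\begin{theorem}\label{t:main}
Let $\alpha$ be a contact form on a closed manifold $X$ of dimension $2n+1$, $n\geq1$. For every $p\in[1,\infty)$ and every $\eps>0$ there is $u\in\cC^\infty(X,\R)$ with
\begin{equation}\label{e:main}
\|u\|_{W^{2,p}(X)}<\eps
\end{equation}
such that $e^u\alpha$ is adapted to an open book whose pages are global hypersurfaces of section with return time less than $\eps$.

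If the closed Reeb orbits of $\alpha$ cover a set of volume zero, we can arrange in addition that $\vol(\supp u)<\eps$.
\end{theorem}

By the Sobolev embedding theorem, \eqref{e:main} contains the conjecture of Presas. It also shows that the Reeb vector fields converge in $W^{1,p}$.

Theorem~\ref{t:main} is deduced from two results, which involve the following quantities. Let $J$ be a complex structure on $\xi$ which is compatible, meaning that $g_J:=d\alpha(\cdot,J\cdot)$ is an inner product on $\xi$. Write $\pi v:=v-\alpha(v)R$ for $v\in TX$ and put
\begin{equation}\label{e:tau}
\tau_J(x):=\max_{0\neq v\in\xi_x}\frac{|(\mathcal{L}_Rg_J)(v,v)|}{g_J(v,v)},\qquad
\Lambda_J(x):=\max_{v\in T_xX,\ |v|=1}g_J(\pi v,\pi v).
\end{equation}
Up to a constant factor, $\tau_J$ is the operator norm of the Webster torsion. We call $(J,w)$ an \emph{admissible pair} for $\alpha$ if $w$ is a smooth positive function on $X$ and
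\begin{equation}\label{e:adm}
\tau_J\leq w\ \text{ on $X$},\qquad \int_\gamma w\,\alpha>16\ \text{ for every closed Reeb orbit $\gamma$}.
\end{equation}
For any $J$, a large constant $w$ gives an admissible pair. The first result bounds, point by point, the cost of making $\alpha$ adapted.

\begin{theorem}\label{t:quant}
There are constants $C,\sigma_0>0$, depending only on $n$, with the following property. Let $(J,w)$ be an admissible pair for $\alpha$ and let $0<\sigma\leq\sigma_0$. For all large $k$ there are $f_k\in\cC^\infty(X,\C)$ and $h_k\in\cC^\infty(X,\R)$ such that $\alpha_k:=\alpha/(1+h_k)$ is adapted to the open book $(f_k^{-1}(0),\arg f_k)$ and
\begin{align}
&|R_{\alpha_k}f_k-ikf_k|\leq K|f_k|\quad\text{on $X$},\label{e:freq}\\
&\|h_k\|_{\cC^j(X)}\leq K_j\,k^{j/2-1},\quad j=0,1,2,\ldots,\label{e:Cj}\\
&|\nabla^2h_k|\leq C\sigma^{-1}w\Lambda_J+Kk^{-1/2}\quad\text{on $X$},\label{e:hess}\\
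&\int_{\supp h_k}\alpha\wedge(d\alpha)^n\leq C\sigma^2\int_X\alpha\wedge(d\alpha)^n,\label{e:supp}
\end{align}
where $K$ and $K_j$ do not depend on $k$.
\end{theorem}

The bound \eqref{e:Cj} does not decay when $j=2$. To make second derivatives small we must therefore make $w\Lambda_J$ small in $L^p$. For a fixed form this can be impossible. Indeed, $\tau_J$ bounds the growth rate of $g_J$ under the linearized flow, so positive Lyapunov exponents give a lower bound for $\|w\|_{L^1}$ which is independent of $J$. The second result removes this obstacle by a preliminary perturbation.

\begin{theorem}\label{t:weight}
Assume that the closed Reeb orbits of $\alpha$ cover a set of volume zero. For every $p\in[1,\infty)$ and $\eps\in(0,1)$ there are $h\in\cC^\infty(X,\R)$ and an admissible pair $(J,w)$ for $\alpha/(1+h)$ such that
\begin{equation}\label{e:weight}
\|h\|_{\cC^1}+\|h\|_{W^{2,p}}+\vol(\supp h)+\|w\Lambda_J\|_{L^p}<\eps.
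\end{equation}
Here $\Lambda_J$ is computed with respect to $\alpha/(1+h)$.
\end{theorem}

\begin{remark}\label{r:methods}
(i) The proof of Theorem~\ref{t:quant} uses Donaldson's peak functions and globalization scheme~\cite{Do96}, and Auroux's transversality for one-parameter families~\cite{Au97,Au02}. Taking $\arg f_k$ as the fibration is the idea of Giroux and Mohsen. The functions of~\cite{IMP00} satisfy $Rf_k-ikf_k=O(k^{1/2})$. Our peaks have width $k^{-1/2}$ along $\xi$ but length of order $1/w$ along $R$, and this yields $|Rf_k-ikf_k|\leq Cw$ with $C=C(n)$. They are analogous to CR functions in a spectral window of bounded width around $k$ for the Toeplitz operator of $-iR$; compare~\cite{HHMS23} for windows of width proportional to $k$.

(ii) Cancelling exponential growth by rotations inserted along Rokhlin towers is a method of Ma\~n\'e, developed in~\cite{Bo02,BV05}. For linear cocycles in $L^p$ see~\cite{AB03}. Theorem~\ref{t:weight} needs more than small exponents, since $\Lambda_J$ is exponential in the accumulated distortion. We show that $n$ rotations make any path of symplectic matrices end at a unitary matrix (Lemma~\ref{l:BU}). The argument is modeled on the Borsuk--Ulam proof of the Hobby--Rice theorem~\cite{HR65,Pi76}.

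(iii) We make no claim about approximation in $\cC^2$. Theorem~\ref{t:weight} cannot hold with $h$ small in $\cC^2$ when the flow is Anosov. Nor do we prove that our pages are Weinstein, a property of the open books in~\cite{Gi02}.
\end{remark}

The binding is again a contact manifold, and Theorem~\ref{t:main} can be iterated.

\begin{theorem}\label{t:flag}
For $\alpha$, $p$ and $\eps$ as in Theorem~\ref{t:main}, there are $u\in\cC^\infty(X,\R)$ with $\|u\|_{W^{2,p}}<\eps$ and closed contact submanifolds
\[
X=B_0\supset B_1\supset\cdots\supset B_n,\qquad \dim B_j=2(n-j)+1,
\]
invariant under the Reeb flow of $e^u\alpha$, with the following property. For $j<n$, the restriction of $e^u\alpha$ to $B_j$ is adapted to an open book with binding $B_{j+1}$ whose pages are global hypersurfaces of section.
\end{theorem}

\begin{example}\label{ex:circle}
Let $L$ be a Hermitian line bundle with a connection of curvature $-i\omega$ over a closed symplectic manifold $(M,\omega)$. Let $X$ be the circle bundle of $L^*$ with its connection form $\alpha$. Sections of $L^k$ are the functions on $X$ with $Rf=ikf$. If $f$ is one of Donaldson's sections~\cite{Do96}, the correction \eqref{e:defh} below vanishes. Hence $\alpha$ itself is adapted to an open book, whose binding is the preimage of the Donaldson divisor. For a general contact form, \eqref{e:freq} takes the place of this exact equivariance.
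\end{example}

\section{Preliminaries}\label{s:prelim}

\subsection{Notations}
On $\C^n$ we write $\omega_0=\sum dx_j\wedge dy_j$ and $\lambda_0=\frac12\omega_0(z,dz)$. An inner product on a symplectic vector space $(E,\omega)$ is compatible if it equals $\omega(\cdot,J\cdot)$ for a complex structure $J$. The compatible inner products form the symmetric space $Sp(2n,\R)/U(n)$. Any two of them are joined by a unique geodesic, which depends smoothly on its endpoints.

We fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. A constant is \emph{universal} if it depends only on $n$. The letter $C$ without an index denotes universal constants, which may change from line to line. For a function $h$ on $X$, $\nabla^2h$ is the Hessian in the fixed Riemannian metric. The Reeb flow is denoted by $\phi^t$.

For a function $F$ of $u\in\C^n$ we put
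\[
\mathcal{D}F:=dF-\tfrac i2\,\omega_0(u,du)F=\mathcal{D}'F+\mathcal{D}''F,
\]
where $\mathcal{D}'F$ is complex linear and $\mathcal{D}''F$ is antilinear. If $F=e^{-|u|^2/4}G$, then
\begin{equation}\label{e:model}
\mathcal{D}''F=e^{-|u|^2/4}\,\ddbar G,\qquad
\mathcal{D}'F=e^{-|u|^2/4}\Big(\pr G-\tfrac12G\sum\overline u_j\,du_j\Big).
\end{equation}
The operators $\mathcal{D}'$ and $\mathcal{D}''$ commute with unitary changes of variables and with the twisted translations $F\mapsto e^{\frac i2\omega_0(a,u)}F(u-a)$.

\subsection{Some standard results in transversality and ergodic theory}
We use the following local result of Auroux. It is the case $m=1$ of~\cite[Proposition 4]{Au02}, with the conclusion stated in the form that we need.

\begin{theorem}\label{t:Auroux}
There is a universal $d\geq1$ with the following property. Let $0<\delta<1/4$ and $\eta=\delta(\log\delta^{-1})^{-d}$. Let $G_s$, $s\in[-1,1]$, be a smooth family of complex functions on $\{u\in\C^n;\,|u|\leq 11/10\}$ with $|G_s|\leq1$ and $\|\ddbar G_s\|_{\cC^1}\leq\eta$. Then there is a continuous path $c(s)=(c_0(s),\ldots,c_n(s))\in\C^{n+1}$, $|c(s)|\leq\delta$, such that $\widetilde G_s:=G_s+c_0(s)+\sum_{j=1}^nc_j(s)u_j$ satisfies
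\[
|\widetilde G_s|+|d\widetilde G_s|\geq\eta\quad\text{for $|u|\leq1$, $|s|\leq1$}.
\]
\end{theorem}

A \emph{tower of height $T$} is a set $\{\phi^t(z);\,z\in D,\ 0\leq t\leq T\}$, where $D$ is a closed ball in a Darboux chart for $d\alpha$ on a hypersurface transverse to $R$, and $(z,t)\mapsto\phi^t(z)$ is injective. We identify it with $D\times[0,T]$. The next statement is the usual smooth form of Rokhlin's lemma.

\begin{lemma}\label{l:Rokhlin}
Assume that the closed Reeb orbits cover a set of volume zero. For all $T,\delta>0$ there are finitely many disjoint towers of height $T$ whose complement has volume less than $\delta$.
\end{lemma}

\begin{proof}
Take finitely many disjoint closed transverse discs such that the union $\Sigma$ of their interiors meets every orbit segment of time length one. The first return map $P$ of $\Sigma$ is a Borel bijection which preserves the finite measure $|(d\alpha)^n|$ and is aperiodic almost everywhere. Its return time lies in some interval $[c,2]$, $c>0$. Given $m$ and $\delta'>0$, Rokhlin's lemma~\cite{Ha56} provides a Borel set $E$ such that $E,PE,\ldots,P^{m-1}E$ are disjoint and cover $\Sigma$ up to measure $\delta'$.

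The half-open orbit segments from $E$ to the $m$-th return are disjoint, have length at least $cm$, and cover $X$ up to volume $O(\delta')$. Cut each of them, from its initial point, into pieces of length $T+\delta'$. Discard the remainder, and keep the initial closed segment of length $T$ of each piece. For small $\delta'$ and large $m$, the volume lost is as small as we wish. The initial points of the retained segments form Borel subsets of finitely many transversals $\phi^{j(T+\delta')}(\Sigma)$.

Replace these subsets by compact subsets of almost the same measure. By compactness, the segments of length $T$ remain embedded and disjoint over small open neighborhoods of these compact sets in the transversals. By Vitali's covering theorem, we can almost fill the neighborhoods with finitely many disjoint Darboux balls.
\end{proof}

\subsection{Contact geometry}
For $H\in\cC^\infty(X,\R)$, let $Y_H$ be the section of $\xi$ with $d\alpha(Y_H,\cdot)=-dH$ on $\xi$. Then $Y_HG=d\alpha(Y_H,Y_G)=-Y_GH$. If $h>-1$, the Reeb vector field of $\alpha/(1+h)$ is
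\begin{equation}\label{e:Reeb}
R_{\alpha/(1+h)}=(1+h)R+Y_h.
\end{equation}

\begin{definition}\label{d:strong}
We say that $\alpha$ is \emph{strongly adapted} to $f\in\cC^\infty(X,\C)$ if
\begin{enumerate}
\item[(i)] $d\alpha(Y_{\re f},Y_{\im f})>0$ at every zero of $f$;
\item[(ii)] $|Rf-ikf|\leq K|f|$ on $X$ for some constants $0\leq K<k$.
\end{enumerate}
\end{definition}

Condition (i) is unchanged when $\alpha$ is multiplied by a positive function.

\begin{lemma}\label{l:strong}
If $\alpha$ is strongly adapted to $f$, then $(f^{-1}(0),\arg f)$ is an open book to which $\alpha$ is adapted. Its pages are global hypersurfaces of section, with return time between $2\pi/(k+K)$ and $2\pi/(k-K)$.
\end{lemma}

\begin{proof}
By (i), zero is a regular value of $f$. So $B=f^{-1}(0)$ has a neighborhood $B\times D^2$ on which $f$ is the second projection. By (ii), $\theta=\arg f$ satisfies
\[
d\theta(R)=\im(Rf/f)\in[k-K,k+K]
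\]
outside $B$, and $R$ is tangent to $B$. By Ehresmann's theorem $\theta$ is a fibration. Its fibers are transverse to $R$, hence symplectic, and the bounds on the return time follow. Stokes' theorem shows that $B$ is not empty.

By (i), $\xi\cap TB$ is the symplectic complement in $\xi$ of the symplectic plane spanned by $Y_{\re f}$ and $Y_{\im f}$. Hence $\alpha_B=\alpha|_{TB}$ is a contact form. Moreover, along $B$ the form $\alpha\wedge(d\alpha)^n$ is a positive multiple of $d\re f\wedge d\im f\wedge\alpha_B\wedge(d\alpha_B)^{n-1}$. Since $d\re f\wedge d\im f=|f|\,d\theta\wedge(-d|f|)$, this is the required boundary orientation.
\end{proof}

\section{Proofs of Theorems~\ref{t:main}, \ref{t:quant}, \ref{t:weight} and~\ref{t:flag}}\label{s:proofs}

We begin with Theorem~\ref{t:quant}. Until its proof is complete, we fix an admissible pair $(J,w)$ for $\alpha$. The main task is to keep certain constants universal, although $J$ and $w$ are arbitrary. How large $k$ must be is allowed to depend on all the data.

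By Darboux's theorem, for each $x\in X$ there is an embedding $\psi_x$ of a ball $\{|z|<r_0\}\subset\C^n$ into $X$ such that $\psi_x(0)=x$, $\psi_x^*\alpha=\lambda_0$, and $d\psi_x(0)$ is a unitary map onto $(\xi_x,J,g_J)$. We obtain these maps from finitely many Darboux charts by Heisenberg translations and linear symplectic maps from a compact set. Thus $r_0$ and the bounds on all derivatives are uniform in $x$. In the coordinates $(z,t)\mapsto\phi^t(\psi_x(z))$ we have $\alpha=dt+\lambda_0$. Put
\[
s(z,t):=\int_0^tw\big(\phi^{t'}(\psi_x(z))\big)\,dt'.
\]
This is the time parameter of the vector field $R/w$, whose periods exceed $16$ by \eqref{e:adm}. By compactness we can decrease $r_0$ so that $(z,s)$, $|z|<r_0$, $|s|\leq8$, are coordinates on an embedded box for every $x$.

Along $z=0$, the inner product $g_J$ is $|P_s\cdot|^2$ for a unique positive symmetric symplectic matrix $P_s$, and $P_0=I$. The inequality $\tau_J\leq w$ says that $|\pr_s|P_sv|^2|\leq|P_sv|^2$ for all $v$. Hence
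\begin{equation}\label{e:P}
|P_s|+|P_s^{-1}|+|\pr_sP_s|\leq C\quad\text{for $|s|\leq8$}.
\end{equation}
Put $u:=k^{1/2}P_sz$. We call $(u,s)$ the \emph{chart at $x$}, and we write
\[
Q_x(A,S):=\{|u|\leq A,\ |s|\leq S\}.
\]
The \emph{amplitude} of a function $f$ in this chart is $F:=e^{-ikt}f$, regarded as a function of $(u,s)$. Below, $o(1)$ denotes a term which tends to zero as $k\to\infty$, uniformly in the center of the chart and for bounded $u$. In formulas between smooth functions of $(u,s)$, the same holds for all its derivatives.

For $v\in\C^n$, let $\widehat v$ be the local section of $\xi$ with $dz(\widehat v)=k^{-1/2}P_s^{-1}v$. Then
\[
d\alpha(\widehat v,\widehat{v'})=k^{-1}\omega_0(v,v'),\quad
dt(\widehat v)=-\tfrac1{2k}\omega_0(u,v),\quad ds(\widehat v)=o(1),\quad du(\widehat v)=v+o(1).
\]
If all derivatives of $F$ are bounded independently of $k$, it follows that
\begin{equation}\label{e:deriv}
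\begin{split}
&\widehat vf=e^{ikt}\big(\mathcal{D}F(v)+o(1)\big),\\
&Rf-ikf=e^{ikt}\,w\,\mathcal{V}F,\qquad \mathcal{V}:=\pr_s+\big((\pr_sP_s)P_s^{-1}u\big)\cdot\pr_u.
\end{split}
\end{equation}
Let $\pr_Jf$ be the complex linear part of $df|_\xi$, with its operator norm for $g_J$. We introduce two functions on $X$,
\[
m(f):=|f|+k^{-1/2}|\pr_Jf|,\qquad b(f):=k^{-1}d\alpha(Y_{\re f},Y_{\im f}).
\]
For the standard basis $e_j$ of $\C^n$ we have $b(f)=\sum_j\im\big(\overline{\widehat{e_j}f}\cdot\widehat{ie_j}f\big)$. So \eqref{e:deriv} gives, in every chart,
\begin{equation}\label{e:mb}
m(f)=|F|+|\mathcal{D}'F|+o(1),\qquad b(f)=|\mathcal{D}'F|^2-|\mathcal{D}''F|^2+o(1).
\end{equation}

\begin{lemma}\label{l:charts}
Fix $A\geq1$ and let $k$ be large. If $Q_x(A,2)$ meets $Q_y(A,2)$, then $Q_y(A,2)$ lies in the chart at $x$. On it, the functions $u',s',t'$ of the chart at $y$ satisfy
\begin{equation}\label{e:trans}
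\begin{split}
&s'=s-s_0+o(1),\qquad u'=U_s(u-a_s)+o(1),\\
&kt'=kt+\tfrac12\omega_0(a_s,u)+\vartheta+o(1).
\end{split}
\end{equation}
Here $s_0\in[-5,5]$ and $\vartheta\in\R$ are constants, $U_s$ is unitary, $|\pr_sU_s|\leq C$, and $a_s\in\C^n$ satisfies $|a_s|+|\pr_sa_s|\leq C|a_{\tilde s}|$ for all $s,\tilde s\in[-8,8]$.
\end{lemma}

\begin{proof}
The point $y$ is at distance $O(k^{-1/2})$ from a point which is reached from $Q_x(A,2)$ by following $R/w$ for a time in $[-2,2]$. So $y$ has coordinates $(z_0,s_0)$ in the box at $x$, with $z_0=O(k^{-1/2})$ and $|s_0|\leq5$. This gives the inclusion.

Both boxes are flow boxes for $R$ and for $R/w$. Hence $z'=\kappa(z)$ for a symplectic map $\kappa$ with $\kappa(z_0)=0$, and $s'-s$ and $t'-t$ depend only on $z$. All derivatives of these functions are bounded uniformly, and $d(t'-t)=\lambda_0-\kappa^*\lambda_0$. Put $a_s=k^{1/2}P_sz_0$. Taylor expansion at $z_0$ gives \eqref{e:trans} with
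\[
M_s=P'_{s-s_0}\,d\kappa(z_0)\,P_s^{-1}
\]
in place of $U_s$, where $P'$ belongs to the chart at $y$. The matrices $P_s$ and $P'_{s-s_0}$ describe $g_J$ along two orbits at distance $O(k^{-1/2})$. Thus the symplectic matrix $M_s$ is an isometry up to $o(1)$, and we let $U_s$ be the unitary factor of its polar decomposition. The stated bounds follow from \eqref{e:P}.
\end{proof}

Let $c>0$ be a small universal constant. Choose a maximal set $\mathcal{Y}=\mathcal{Y}_k\subset X$ for which the boxes $Q_y(c,c)$, $y\in\mathcal{Y}$, are disjoint. It is finite. Each $Q_x(c,c)$ meets one of these boxes, so Lemma~\ref{l:charts} gives
\begin{equation}\label{e:cover}
X=\bigcup_{y\in\mathcal{Y}}Q_y(1,1).
\end{equation}
If $Q_y(A,2)$ meets $Q_x(A,2)$, then $Q_y(c,c)\subset Q_x(CA,6)$, again by Lemma~\ref{l:charts}. The changes of charts preserve Lebesgue measure in $(u,s)$ up to a factor $1+o(1)$. Therefore, for each fixed $A\geq1$, all large $k$ and all $x$,
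\begin{equation}\label{e:count}
\#\{y\in\mathcal{Y};\ Q_y(A,2)\cap Q_x(A,2)\neq\emptyset\}\leq CA^{2n}.
\end{equation}

Let $\rho\geq2$ be a constant, to be chosen later. For $y\in\mathcal{Y}$ and a smooth path $c^y\colon\R\to\C^{n+1}$ supported in $[-2,2]$, let $f_y$ be the smooth function on $X$, supported in $Q_y(2\rho,2)$, whose amplitude in the chart at $y$ is
\begin{equation}\label{e:peak}
\Big(c^y_0(s)+\sum_{j=1}^nc^y_j(s)u_j\Big)e^{-|u|^2/4}\chi(|u|/\rho).
\end{equation}

\begin{lemma}\label{l:sums}
There is a universal $C_1\geq1$, independent of $\rho$, with the following property. Fix $0<\delta\leq1$, $L\geq0$ and $A\geq1$. Suppose that $|c^y|\leq\delta$ and $|\pr_sc^y|\leq L$ for all $y$, and that all higher derivatives of the $c^y$ are bounded independently of $y$ and $k$. Let $f=\sum_yf_y$ and let $k$ be large. Then the following hold.
\begin{enumerate}
\item[(i)] $m(f)\leq C_1\delta$ on $X$. At any point $x$, the sum of $m(f_y)(x)$ over those $y$ with $x\notin Q_y(A,2)$ is at most $C_1\delta e^{-A^2/8}$.
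\item[(ii)] On every box $Q_x(2,2)$, the amplitude $F$ of $f$ satisfies
\[
\|F(\cdot,s)\|_{\cC^3}\leq C_1,\quad \|\pr_sF(\cdot,s)\|_{\cC^2}\leq C_1(1+L),\quad \|\mathcal{D}''F(\cdot,s)\|_{\cC^1}\leq C_1e^{-\rho^2/8},
\]
and all derivatives of $F$ are bounded independently of $x$ and $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:trans}, the amplitude of $f_y$ in the chart at $x$ is obtained from \eqref{e:peak}, up to $o(1)$, by a shift in $s$, the unitary map $U_s$, the twisted translation by $a_s$ and a constant phase. Consider a point of $Q_x(2,2)$ with $|u-a_s|=r$. There this model expression and its $u$-derivatives up to order three are at most $C\delta(1+r)^Ce^{-r^2/4}$. The same holds after one derivative in $s$, with $1+L$ in place of $\delta$. By \eqref{e:model}, the model expression is annihilated by $\mathcal{D}''$ where $r<\rho$.

By \eqref{e:count}, at a given point at most $C(1+r)^{2n}$ peaks contribute with $|u-a_s|\leq r$. We need this only for integers $r\leq2\rho+2$. Summing the Gaussian bounds, and their tails, gives the estimates. The number of error terms $o(1)$ at a point is bounded independently of $k$, so these terms are absorbed when $k$ is large.
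\end{proof}

\begin{theorem}\label{t:transverse}
There are universal constants $C,\eta>0$ such that, for all large $k$, there is $f\in\cC^\infty(X,\C)$ whose amplitude on every box $Q_x(2,2)$ satisfies
\begin{equation}\label{e:transverse}
\|F(\cdot,s)\|_{\cC^3}+\|\mathcal{V}F(\cdot,s)\|_{\cC^2}\leq C,\qquad |F|+|\mathcal{D}'F|\geq\eta,\qquad |\mathcal{D}''F|\leq\eta/10.
\end{equation}
All derivatives of $F$ are bounded there independently of $x$ and $k$.
\end{theorem}

\begin{proof}
We first fix the constants. Let $c_*\in(0,1)$ be a small universal constant, specified below in terms of $C_1$ and $d$ only. Define
\[
\delta_1=\tfrac18,\qquad \eta_j=c_*\,\delta_j(\log\delta_j^{-1})^{-d},\qquad \delta_{j+1}=\frac{\eta_j}{2C_1}.
\]
The numbers $\ell_j=\log\delta_j^{-1}$ satisfy $\ell_{j+1}=\ell_j+d\log\ell_j+C$. Hence $\ell_j\leq Cj^2$.

Given $A\geq2$, the bound \eqref{e:count} lets us partition $\mathcal{Y}$ into $N\leq CA^{2n}$ sets $\mathcal{Y}_1,\ldots,\mathcal{Y}_N$, with $N$ depending only on $n$ and $A$, such that the boxes $Q_y(A,2)$, $y\in\mathcal{Y}_j$, are disjoint for each $j$. Since $\ell_N\leq CA^{4n}$, we can fix a universal $A$ with
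\begin{equation}\label{e:A}
C_1\delta_je^{-A^2/8}\leq\eta_j,\qquad j=1,\ldots,N.
\end{equation}
We then fix a universal $\rho$ such that $C_1e^{-\rho^2/8}$ is a sufficiently small universal multiple of $\eta_N$.

We shall choose the paths $c^y$, $y\in\mathcal{Y}_j$, by induction on $j$. They will satisfy $|c^y|\leq\delta_j$, and each of their derivatives will have a universal bound. Writing $f^{(j)}$ for the sum of the $f_y$ over $\mathcal{Y}_1\cup\cdots\cup\mathcal{Y}_j$, and $f^{(0)}=0$, we require
\begin{equation}\label{e:ind}
m(f^{(j)})\geq\eta_j\quad\text{on $Q_y(1,1)$ for all $y\in\mathcal{Y}_1\cup\cdots\cup\mathcal{Y}_j$}.
\end{equation}

Suppose that $f^{(j-1)}$ has been constructed. Let $y\in\mathcal{Y}_j$, and let $F$ be the amplitude of $f^{(j-1)}$ in the chart at $y$. For $c\in\C^{n+1}$ put
\[
F_c=F+\Big(c_0+\sum_{l=1}^nc_lu_l\Big)e^{-|u|^2/4},\qquad
\mu(s,c)=\min_{|u|\leq1}\big(|F_c|+|\mathcal{D}'F_c|\big)(u,s).
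\]
Apply Theorem~\ref{t:Auroux} to $G_s=e^{|u|^2/4}F(\cdot,s)/(2C_1)$ with $\delta=\delta_j/(2C_1)$. By \eqref{e:model}, Lemma~\ref{l:sums} and the choice of $\rho$, its hypotheses hold. Moreover $|\ddbar G_s|$ is less than half of the lower bound in its conclusion. Using \eqref{e:model} again, we get a continuous path $c(s)$ with
\[
|c(s)|\leq\delta_j,\qquad \mu(s,c(s))\geq C^{-1}\delta_j(\log\delta_j^{-1})^{-d},\qquad |s|\leq1.
\]
This constant $C$ depends only on $C_1$ and $d$. We choose $c_*$ so that the last lower bound is at least $4\eta_j$.

Theorem~\ref{t:Auroux} gives no bound on the speed of $c(s)$, so we modify the path. By Lemma~\ref{l:sums} and the induction hypothesis, $\mu$ has a universal Lipschitz constant. Choose a universal $r\in(0,1)$ such that $\mu$ changes by at most $\eta_j$ when $s$ and $c$ each change by at most $r$. Divide $[-1,1]$ into intervals $I$ of length between $r/2$ and $r$.

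A maximal $r$-separated subset of $c(I)$ has universally bounded cardinality. Since $c(I)$ is connected, joining its points at distance at most $2r$ gives a connected graph. So the endpoints of $c|_I$ are joined by a polygonal path with a universally bounded number of edges, lying within distance $r$ of $c(I)$ and in the ball $\{|c|\leq\delta_j\}$. Parametrize it smoothly over $I$, making it stationary near its vertices. Together these paths define $c^y$ on $[-1,1]$, with universal bounds on each derivative and with
\[
\mu(s,c^y(s))\geq3\eta_j.
\]
Extend $c^y$ by constants outside $[-1,1]$ and multiply it by $\chi(|s|)$.

By \eqref{e:mb}, $m(f^{(j-1)}+f_y)\geq2\eta_j$ on $Q_y(1,1)$ for large $k$. By Lemma~\ref{l:sums}(i) and \eqref{e:A}, the other peaks from $\mathcal{Y}_j$ change $m$ there by at most $\eta_j$. On the boxes treated earlier,
\[
m(f^{(j)})\geq\eta_{j-1}-C_1\delta_j=\eta_{j-1}/2\geq\eta_j.
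\]
This proves \eqref{e:ind}. Take $f=f^{(N)}$ and $\eta=\eta_N/2$. Then \eqref{e:transverse} follows from \eqref{e:cover}, \eqref{e:mb}, \eqref{e:P} and Lemma~\ref{l:sums}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:quant}]
Let $f=f_k$ be given by Theorem~\ref{t:transverse}, and put $b=b(f)$ and $g=Rf-ikf$. By \eqref{e:mb} and \eqref{e:transverse},
\begin{equation}\label{e:b}
b\geq\eta^2/5\quad\text{on $\{|f|\leq\eta/2\}$}.
\end{equation}
In particular Definition~\ref{d:strong}(i) holds. Since $d_uF=\mathcal{D}F+O(|F|)$, there is a universal $\sigma_0\leq\eta/4$ such that $d_uF$ has a right inverse of norm at most $C$ at the points of $Q_x(2,2)$ where $|F|\leq2\sigma_0$. The second $u$-derivatives of $F$ are universally bounded. After decreasing $\sigma_0$, the inverse function theorem therefore gives two facts:
\begin{enumerate}
\item[(a)] if $|F(0,0)|\leq\sigma_0$, then $F(u,0)=0$ for some $u$ with $|u|\leq C|F(0,0)|\leq1$;
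\item[(b)] for $\sigma\leq\sigma_0$ and $|s|\leq1$, the set $\{|u|\leq1;\,|F(u,s)|\leq2\sigma\}$ has measure at most $C\sigma^2$.
\end{enumerate}

We define
\begin{equation}\label{e:defh}
h=h_k:=\chi(|f|/\sigma)\,\frac{\im(f\overline g)}{k\,b}.
\end{equation}
It is smooth by \eqref{e:b}. The oscillating factors $e^{ikt}$ cancel in $f\overline g$. Thus, by \eqref{e:deriv}, in each chart
\begin{equation}\label{e:htilde}
h=k^{-1}w\,\widetilde h,\qquad \widetilde h=\chi(|F|/\sigma)\,\frac{\im\big(F\,\overline{\mathcal{V}F}\big)}{b}.
\end{equation}
All derivatives of $\widetilde h$ in $(u,s)$ are bounded independently of $k$. On its support $|F|\leq2\sigma$, so \eqref{e:mb}, \eqref{e:transverse} and \eqref{e:b} give $|\pr_u^2\widetilde h|\leq C/\sigma$.

In the coordinates $(z,s)$, which do not depend on $k$, a $z$-derivative of $\widetilde h$ costs a factor $O(k^{1/2})$ and an $s$-derivative costs $O(1)$. This proves \eqref{e:Cj}. At the center $x$ of the chart it also gives, for unit vectors $v\in T_xX$,
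\[
\nabla^2h(v,v)=w(x)\,\pr_u^2\widetilde h\big(dz(v),dz(v)\big)+O(k^{-1/2}).
\]
Since $|dz(v)|^2=g_J(\pi v,\pi v)\leq\Lambda_J(x)$, we obtain \eqref{e:hess}.

In a chart, $\alpha\wedge(d\alpha)^n$ has density $n!\,k^{-n}w^{-1}$. On $Q_y(1,1)$ this is a function of $s$ alone, up to a factor $1+o(1)$. By (b), $\supp h$ occupies a fraction at most $C\sigma^2$ of each $Q_y(1,1)$. By \eqref{e:cover} and \eqref{e:count}, these boxes cover $X$ with universally bounded multiplicity. This proves \eqref{e:supp}.

It remains to prove \eqref{e:freq}. By \eqref{e:Reeb},
\[
E:=R_{\alpha_k}f-ikf=ikhf+(1+h)g+Y_hf.
\]
We claim that $E$ vanishes on $B=f^{-1}(0)$. Near $B$ we have $h=a_1\re f+a_2\im f$, where $a_1+ia_2=ig/(kb)$. Also $Y_{\re f}f=ikb$ and $Y_{\im f}f=-kb$. Hence on $B$ we have $h=0$ and
\[
Y_hf=ikb\,(a_1+ia_2)=-g,
\]
which proves the claim.

In a chart,
\[
Y_hf=k\sum_{j=1}^n\big((\widehat{e_j}h)(\widehat{ie_j}f)-(\widehat{ie_j}h)(\widehat{e_j}f)\big).
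\]
By \eqref{e:deriv} and \eqref{e:htilde}, the amplitude of $E$ is therefore bounded in $\cC^1$ on $Q_x(2,2)$, independently of $x$ and $k$. If $|f(x)|\leq\sigma_0$, this bound, (a) and the claim give $|E(x)|\leq K|f(x)|$. If $|f(x)|>\sigma_0$, the same inequality follows from the boundedness of $E$. This is \eqref{e:freq}. For $k>K$ the form $\alpha_k$ is strongly adapted to $f$, and Lemma~\ref{l:strong} completes the proof.
\end{proof}

We turn to Theorem~\ref{t:weight}. Its linear counterpart is the following statement. The number of rotations in it does not depend on the path.

\begin{lemma}\label{l:BU}
Let $g_t$, $t\in[t_-,t_+]$, be a continuous path of compatible inner products on a symplectic vector space $E$ of dimension $2n$. There are $t_-\leq t_1\leq\cdots\leq t_n\leq t_+$ and linear symplectic maps $U_1,\ldots,U_n$ of $E$ such that $U_j$ preserves $g_{t_j}$ and $U_n\cdots U_1$ is an isometry from $(E,g_{t_-})$ to $(E,g_{t_+})$.
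\end{lemma}

\begin{proof}
For $b\in\R^n$ let $\Delta(b)=\sum_l(e^{b_l}dx_l^2+e^{-b_l}dy_l^2)$, a compatible inner product on $\R^{2n}$. By the Cartan decomposition, any pair $(g,g')$ of compatible inner products is symplectically isomorphic to $(\Delta(0),\Delta(a))$ for a unique $a=a(g,g')$ with $a_1\geq\cdots\geq a_n\geq0$. The vector $a(g,g')$ is continuous in the pair and vanishes when $g=g'$. The map $(x,y)\mapsto(y,-x)$ exchanges $\Delta(b)$ and $\Delta(-b)$, and diagonal symplectic maps translate $b$. So $(g,g')$ is also isomorphic to $(\Delta(b),\Delta(b\pm a))$, for every $b$ and either sign.

For $\zeta=(\zeta_0,\ldots,\zeta_n)\in S^n$, put $t_j=t_-+(t_+-t_-)\sum_{l<j}\zeta_l^2$ for $0\leq j\leq n+1$, and define
\[
\Phi(\zeta)=\sum_{j=0}^n\operatorname{sgn}(\zeta_j)\,a(g_{t_j},g_{t_{j+1}})\in\R^n.
\]
This map is odd. It is continuous, because the $j$-th term tends to zero with $\zeta_j$. By the Borsuk--Ulam theorem it has a zero $\zeta$, which we fix.

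Let $b^j$ be the sum of the terms of $\Phi(\zeta)$ with index less than $j$. Then $b^0=b^{n+1}=0$. For $0\leq j\leq n$, choose a symplectic isomorphism $L_j\colon E\to\R^{2n}$ which takes $(g_{t_j},g_{t_{j+1}})$ to $(\Delta(b^j),\Delta(b^{j+1}))$. Then $U_j=L_j^{-1}L_{j-1}$ preserves $g_{t_j}$, and $U_n\cdots U_1=L_n^{-1}L_0$ takes $g_{t_-}$ to $g_{t_+}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:weight}]
Fix a compatible complex structure $J_0$. Let $\delta>0$ be small and let $T>n+3$. In this proof $C_\alpha$ denotes constants which depend only on $\alpha$, $J_0$, $p$ and the Riemannian metric. Constants $C_\delta$ may depend on $\delta$ as well. Neither kind depends on $T$.

\smallskip
\emph{Step 1: towers.} Take disjoint towers $D\times[0,T]$ as in Lemma~\ref{l:Rokhlin}. We carry out the same construction in each of them. In a tower, $\alpha=dt+\lambda$, where $\lambda$ is a one-form on $D$ with $d\lambda=\omega_0$. Projection along $R$ identifies $\xi_{(z,t)}$ with $\R^{2n}$. It turns $g_{J_0}$ into compatible inner products $g_{z,t}$ with
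\begin{equation}\label{e:slow}
|\pr_tg_{z,t}(v,v)|\leq C_\alpha\,g_{z,t}(v,v).
\end{equation}
By a further use of Vitali's theorem, we may assume that $D$ is so small that $\frac12g_t\leq g_{z,t}\leq2g_t$ on the tower, where $g_t$ is the value at the center of $D$.

Apply Lemma~\ref{l:BU} to $g_t$, $t\in[1,T-n-1]$. We obtain times $t_j$ and maps $U_j$. The intervals $I_j=[t_j+j-1,t_j+j]$, $1\leq j\leq n$, lie in $[1,T-1]$ in increasing order and have disjoint interiors. By \eqref{e:slow}, $g_{z,t}$ and $g_{t_j}$ are comparable within a factor $C_\alpha$ for $t\in I_j$. For the same reason,
\begin{equation}\label{e:U}
U:=U_n\cdots U_1\ \text{ is $C_\alpha$-bi-Lipschitz from $g_{z,0}$ to $g_{z',T}$ for all $z,z'\in D$}.
\end{equation}

\smallskip
\emph{Step 2: inserting the rotations.} Let $|\cdot|_j$ be the norm of $g_{t_j}$. Being unitary, $U_j$ is the time-one map of a quadratic Hamiltonian $q_j$ whose flow preserves $|\cdot|_j$ and which satisfies $|q_j(v)|\leq\frac\pi2|v|_j^2$. Let $\psi$ be a cut-off function, depending only on $\delta$ and $n$, such that $\psi(|v|_j^2)$ is supported in the open unit ball and equals one near a concentric closed ball of relative volume $1-\delta$. We call the latter the inner ball. Put
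\[
H_j(v)=\psi(|v|_j^2)\,q_j(v).
\]
The flow of $H_j$ preserves $|\cdot|_j$, and its time-one map equals $U_j$ near the inner ball. The second derivatives of $H_j$, measured in $|\cdot|_j$, are at most $C_\delta$.

Let $r>0$ be small. For each $j$, choose finitely many disjoint closed $|\cdot|_j$-balls in the interior of $D$, with centers $z_{jl}$ and radii $r_{jl}\leq r$, which cover a fraction at least $1-\delta$ of $D$. Let $\beta_j$ be a translate of a fixed bump function of integral one, supported in the interior of $I_j$. Define
\[
h(z,t)=\sum_{j=1}^n\beta_j(t)\sum_lr_{jl}^2\,H_j\Big(\frac{z-z_{jl}}{r_{jl}}\Big)
\]
in each tower, and $h=0$ elsewhere.

Keep the towers fixed and let $r\to0$. All derivatives of $h$ of order at most two tend to zero, except those of second order in $z$. These are bounded by $C_\delta$ in the norm $|\cdot|_j$ when $t\in I_j$. For such $t$ and a unit tangent vector $v$ we have $|dz(v)|_j^2\leq C_\alpha g_{J_0}(\pi v,\pi v)\leq C_\alpha$. Hence, for small $r$,
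\begin{equation}\label{e:h}
\|h\|_{\cC^1}\leq\delta,\qquad |\nabla^2h|\leq C_\delta,\qquad \vol(\supp h)\leq C_\alpha/T.
\end{equation}

Put $\alpha'=\alpha/(1+h)$ and $R'=R_{\alpha'}$. By \eqref{e:Reeb}, $dt(R')=1+O(r)$. In the variable $v=(z-z_{jl})/r_{jl}$, for $t\in I_j$, the orbits of $R'$ solve
\[
\frac{dv}{dt}=\beta_j(t)\,X_{H_j}(v)+O(r).
\]
Here $X_{H_j}$ is the Hamiltonian vector field, $\omega_0(X_{H_j},\cdot)=-dH_j$, and the error is $O(r)$ together with its $v$-derivatives.

Let $\kappa_j\colon D\to D$ be the map obtained by following $R'$ across $D\times I_j$. It is the identity near $\pr D$. It preserves $\omega_0$, since $d\alpha'=\omega_0$ at both ends of $I_j$. On the inner balls of the $j$-th family, $d\kappa_j=U_j+O(r)$.

Let $G$ be the set of $z\in D$ such that, for every $j$, the point $\kappa_{j-1}\circ\cdots\circ\kappa_1(z)$ lies in an inner ball of the $j$-th family. It is a compact subset of the interior of $D$, of relative volume at least $1-2n\delta$. On $G$, the differential of $\kappa=\kappa_n\circ\cdots\circ\kappa_1$ is $U+O(r)$. By \eqref{e:U} we can fix $r$ so small that \eqref{e:h} holds, $\frac12\leq dt(R')\leq2$, and
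\begin{equation}\label{e:kappa}
d\kappa(z)\ \text{ is $C_\alpha$-bi-Lipschitz from $g_{z,0}$ to $g_{\kappa(z),T}$ for all $z\in G$}.
\end{equation}

\smallskip
\emph{Step 3: the complex structure.} From now on $g_J$, $\tau_J$ and $\Lambda_J$ refer to $\alpha'$. We change coordinates in the tower: we keep $t$, and we let $z$ be the point at which the $R'$-orbit enters the tower. Then $R'=a\,\pr_t$ with $\frac12\leq a\leq2$, and $d\alpha'=\omega_0$. In these coordinates a compatible complex structure is the same as a family of $\omega_0$-compatible inner products indexed by $(z,t)$, and $\mathcal{L}_{R'}$ acts on this family as $a\,\pr_t$.

Let $g'_{z,t}$ be the family given by $J_0$. For $t\leq1$ it equals $g_{z,t}$, and for $t\geq T-1$ it is the pull-back of $g_{\kappa(z),t}$ by $d\kappa(z)$. By \eqref{e:slow} and \eqref{e:kappa},
\begin{equation}\label{e:ends}
C_\alpha^{-1}g'_{z,0}\leq g'_{z,t}\leq C_\alpha\,g'_{z,0}\quad\text{for $z\in G$ and $t\in[0,1]\cup[T-1,T]$}.
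\end{equation}

Choose a smooth $\beta\colon(0,T)\to[0,1]$ with compact support, equal to one on $[1,T-1]$, with $|\beta'|\leq2$. Choose a smooth $\varphi\colon D\to[0,1]$, supported in the interior of $D$ and equal to one on $G$. At $(z,t)$, let $J$ correspond to the point with parameter $\varphi(z)\beta(t)\in[0,1]$ on the geodesic from $g'_{z,t}$ to $g'_{z,0}$. Put $J=J_0$ outside the towers. Then $J$ is smooth and has the following properties.
\begin{enumerate}
\item On $G\times[1,T-1]$ the inner product is $g'_{z,0}$, which does not depend on $t$. So $\tau_J=0$ there.
\item On $G\times([0,1]\cup[T-1,T])$ we have $\tau_J+\Lambda_J\leq C_\alpha$. This follows from \eqref{e:slow} and \eqref{e:ends}, since geodesic interpolation is smooth and $Sp(2n,\R)$-equivariant.
\item On $(\supp\varphi\setminus G)\times[0,T]$ we have $\tau_J+\Lambda_J\leq M$. The constant $M$ depends on the earlier choices but not on $\varphi$, because only $t$-derivatives enter $\tau_J$.
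\item At all other points $J=J_0$. There $\Lambda_J\leq C_\alpha$ and, by \eqref{e:Reeb}, $\tau_J\leq C_\alpha(1+|\nabla^2h|)$.
\end{enumerate}
Let $\mathcal{K}$ and $\mathcal{N}$ be the unions, over all towers, of the sets in (1) and in (3) respectively. Since $\alpha'\wedge(d\alpha')^n=a^{-1}dt\wedge\omega_0^n$, we have
\begin{equation}\label{e:K}
\vol(X\setminus\mathcal{K})\leq C_\alpha(\delta+1/T).
\end{equation}
As $G$ is compact, we can make $\vol(\mathcal{N})$ as small as we wish by the choice of $\varphi$.

\smallskip
\emph{Step 4: the weight.} Let $\mathcal{O}$ be the complement in $X$ of the sets $\operatorname{int}D\times(\frac12,T-\frac12)$. It is compact and disjoint from $\mathcal{K}$ and from $\supp h$. Let $T_0\in(0,\frac12]$ be a lower bound for the periods of the closed orbits of $R$. A closed orbit of $R'$ which is contained in $\mathcal{O}$ is a closed orbit of $R$. Any other closed orbit of $R'$ crosses a whole tower, and hence crosses some $D\times[0,\frac12]$. In both cases it spends time at least $T_0$ in $\mathcal{O}$.

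Take a continuous function $w_0\colon X\to[0,17/T_0]$ which vanishes on $\mathcal{K}$ and equals $17/T_0$ on $\mathcal{O}$. Since $\tau_J$ is continuous, there is a smooth function $w$ with
\[
\tau_J+w_0<w<\tau_J+w_0+\delta/\max_X\Lambda_J.
\]
Then $(J,w)$ is admissible for $\alpha'$. On $\mathcal{K}$ we have $w\Lambda_J\leq\delta$. By (2)--(4), \eqref{e:h} and \eqref{e:K},
\[
\|w\Lambda_J\|_{L^p}^p\leq C_\alpha(\delta+1/T)+C_\delta/T+C_\alpha(1+M)^{2p}\vol(\mathcal{N}).
\]
Also $\|h\|_{W^{2,p}}^p\leq C_\alpha\delta^p+C_\delta/T$ by \eqref{e:h}. We choose first $\delta$ small, then $T$ large, then the towers and $r$, and finally $\varphi$. This gives \eqref{e:weight}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Nondegenerate forms are $\cC^\infty$-dense among the positive multiples of $\alpha$ (see~\cite[Appendix]{ABW10}), and they have countably many closed orbits. So it suffices to treat the case in which the closed orbits cover a set of volume zero.

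Fix $\sigma\in(0,\sigma_0]$ and $\eps'\in(0,\frac12)$. Theorem~\ref{t:weight}, applied with $\eps'$, gives $h$ and an admissible pair $(J,w)$ for $\alpha'=\alpha/(1+h)$. Theorem~\ref{t:quant}, applied to $\alpha'$, gives $f_k$ and $h_k$. Put
\[
u=-\log(1+h)-\log(1+h_k).
\]
For large $k$, the form $e^u\alpha$ is strongly adapted to $f_k$. By \eqref{e:freq} and Lemma~\ref{l:strong}, the return time of its pages is $2\pi/k+O(k^{-2})$.

By \eqref{e:Cj} and \eqref{e:hess}, $\|h_k\|_{\cC^1}\to0$ and
\[
\limsup_{k\to\infty}\|h_k\|_{W^{2,p}}\leq C\sigma^{-1}\|w\Lambda_J\|_{L^p}\leq C\sigma^{-1}\eps'.
\]
Here it is essential that $C$ does not depend on $\alpha'$, $J$ or $w$. When $\|H\|_{\cC^1}\leq\frac12$ we have $\|\log(1+H)\|_{W^{2,p}}\leq C\|H\|_{W^{2,p}}$. Hence $\|u\|_{W^{2,p}}\leq C\sigma^{-1}\eps'$ for large $k$. By \eqref{e:supp}, $\vol(\supp u)\leq\eps'+C_\alpha\sigma^2$, where $C_\alpha$ depends only on $\alpha$ and the metric. Choosing $\sigma$, then $\eps'$, and then $k$ proves the theorem.
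\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:flag}]
We argue by induction on $n$. The case $n=1$ is Theorem~\ref{t:main}. Let $n\geq2$. We may increase $p$, so we assume $p>2n+1$. By the preceding proof we may also assume that $\alpha$ is strongly adapted to a function $f$. Put $B=f^{-1}(0)$.

Choose a tubular projection $\Pi$ onto $B$ whose fibers are tangent, along $B$, to the planes spanned by $Y_{\re f}$ and $Y_{\im f}$. Fix a cut-off function $\varphi$, supported in the tubular neighborhood and equal to one near $B$. For $h_B\in\cC^\infty(B,\R)$ put $h=\varphi\cdot(h_B\circ\Pi)$.

The vectors $d\Pi(Y_{\re f})$ and $d\Pi(Y_{\im f})$ vanish on $B$, so they are $O(|f|)$. Moreover $Y_hf=-Y_{\re f}h-iY_{\im f}h$ and $Rf=O(|f|)$. Hence
\[
\|h\|_{W^{2,p}(X)}\leq K'\|h_B\|_{W^{2,p}(B)},\qquad |hRf+Y_hf|\leq K'\|h_B\|_{\cC^1(B)}\,|f|,
\]
with $K'$ independent of $h_B$. By \eqref{e:Reeb} and the Sobolev embedding theorem, $\alpha/(1+h)$ is still strongly adapted to $f$ if $\|h_B\|_{W^{2,p}(B)}$ is small enough.

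The induction hypothesis, applied to $(B,\alpha_B)$, gives functions $h_B$ which are arbitrarily small in $W^{2,p}(B)$ and for which $\alpha_B/(1+h_B)$ has a chain $B=B_1\supset\cdots\supset B_n$ as in the statement. This form is the restriction of $\alpha/(1+h)$ to $B$. Since $B$ is invariant, its Reeb flow is the restriction of the Reeb flow on $X$. Thus $u=-\log(1+h)$ has the required properties.
\end{proof}

\end{document}
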